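\documentclass[a4paper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[top=21mm, bottom=22mm, left=22mm, right=22mm]{geometry}
\usepackage[bookmarks=false,hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\def\cP{\mathcal{P}}
\def\cC{\mathcal{C}}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\eps{\varepsilon}
\DeclareMathOperator{\crs}{cr}

\title{\vspace{-0.9cm} The exponents in the Pach--Sharir incidence theorem are optimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A family of curves in the plane has $s$ degrees of freedom and multiplicity $t$ if any two curves meet in at most $t$ points and any $s$ points lie on at most $t$ curves. In 1998, Pach and Sharir proved that $m$ points and $n$ such curves determine
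\[O_{s,t}\Big(m^{\frac{s}{2s-1}}n^{\frac{2s-2}{2s-1}}+m+n\Big)\]
incidences. This was known to be tight only for $s=2$, and for $s\geq 3$ better bounds have since been proved for circles, pseudo-circles and algebraic families of curves.

We show that the Pach--Sharir bound is tight up to a factor of $m^{\eps}$ for every $s$ and all $m,n$, provided that $t$ is sufficiently large in terms of $s$ and $\eps$.

We also construct $n$ points and $n$ curves, any two of which meet at most $k$ times, with $n^{3/2-o_k(1)}$ incidences. The exponent $3/2$ is best possible, and the best previous exponent was $4/3$ for every $k$. We exceed $4/3$ already for $k=9$.

Both results rest on a polygonal path which visits $N^{1-\eps}$ points of the grid $\{0,\dots,N\}^d$ and crosses every hyperplane a bounded number of times.
\end{abstract}

\section{Introduction}

Given a set of points $\cP$ and a family of curves $\cC$, let $I(\cP,\cC)$ be the number of pairs $(x,\gamma)\in\cP\times\cC$ with $x\in\gamma$. Milojevi\'c, Sudakov and Tomon \cite{MST} studied incidences between points and varieties over arbitrary fields, when the incidence graph avoids a fixed complete bipartite graph. For $m$ points and $n$ algebraic curves of bounded degree their bound is $O(m^{1/2}n+m)$, and they showed that it is attained over finite fields. They also observed that this is the limiting form of the classical bounds in real space, and that those bounds are known to be tight only in one special case.

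In the plane, the classical bound is the theorem of Pach and Sharir, which holds for arbitrary curves with boundedly many pairwise intersections. In this paper, we prove that its exponents are optimal in all cases.

\subsection{Curves with $s$ degrees of freedom}

A family of simple curves in $\bR^2$ has \emph{$s$ degrees of freedom and multiplicity $t$} if any two of the curves have at most $t$ common points, and any $s$ points of the plane lie on at most $t$ of the curves. Pach and Sharir \cite{PS} proved that for every set $\cP$ of $m$ points and every such family $\cC$ of $n$ curves,
\begin{equation}\label{eq:PS}
I(\cP,\cC)=O_{s,t}\Big(m^{\frac{s}{2s-1}}n^{\frac{2s-2}{2s-1}}+m+n\Big).
\end{equation}
An extension to varieties in higher dimensions was obtained by Fox, Pach, Sheffer, Suk and Zahl \cite{FPSSZ}.

For $s=2$, this is the Szemer\'edi--Trotter bound \cite{SzT}, which is attained by lines. For $s\geq 3$, no matching construction was known, and (\ref{eq:PS}) has been improved for many natural families. This was done for circles by Aronov and Sharir \cite{AS}, and for pseudo-circles by Agarwal, Nevo, Pach, Pinchasi, Sharir and Smorodinsky \cite{ANPPSS} and by Marcus and Tardos \cite{MT}. Sharir and Zahl \cite{SZ} proved that algebraic curves of bounded degree from an $s$-dimensional family satisfy
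\[I(\cP,\cC)=O\Big(m^{\frac{2s}{5s-4}}n^{\frac{5s-6}{5s-4}+\eps}+m^{2/3}n^{2/3}+m+n\Big)\]
for every $\eps>0$. These results suggest that the exponents in (\ref{eq:PS}) might be improvable for every $s\geq 3$. Our main theorem shows that they are not.

\begin{theorem}\label{thm:main}
For every integer $s\geq 2$ and every $\eps>0$, there exists $t$ such that the following holds. For all positive integers $m,n$, there are a set $\cP$ of $m$ points in $\bR^2$ and a family $\cC$ of $n$ curves with $s$ degrees of freedom and multiplicity $t$ such that
\[I(\cP,\cC)\geq \Omega_{s,\eps}\Big(m^{\frac{s}{2s-1}-\eps}\,n^{\frac{2s-2}{2s-1}}+m+n\Big).\]
\end{theorem}

Our curves are graphs of continuous piecewise quadratic functions on a common interval. Adding the same sufficiently convex function to all of them, and moving the points accordingly, makes every curve convex.

If $n=\lfloor m^\alpha\rfloor$, the first term in Theorem \ref{thm:main} is at least $m^{\frac{s-\alpha}{2s-1}-\eps}n$. Taking $s$ large, we see that curves in the real plane come arbitrarily close to the finite field constructions of \cite{MST}.

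\begin{corollary}
For all $\alpha,\eps>0$ there exists $t$ such that, for every $m$ and $n=\lfloor m^\alpha\rfloor$, there are $m$ points and $n$ curves in $\bR^2$, any two of which meet at most $t$ times, with $\Omega_{\alpha,\eps}(m^{1/2-\eps}n)$ incidences.
\end{corollary}

\subsection{Curves with at most $k$ pairwise intersections}

A family of curves is \emph{$k$-intersecting} if any two of its members have at most $k$ common points. Let $I_k(n)$ be the maximum number of incidences between $n$ points and a $k$-intersecting family of $n$ curves. Such a family has $k+1$ degrees of freedom, so the point-line construction and (\ref{eq:PS}) give
\[\Omega\big(n^{4/3}\big)\leq I_k(n)\leq O_k\Big(n^{\frac32-\frac{1}{4k+2}}\Big).\]
Finding the correct exponent for $k\geq 2$ is a longstanding problem. As Suk and Zhou \cite{SukZhou} recently pointed out, the point-line construction has remained the best lower bound for every $k$. We show that the exponent tends to $3/2$.

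\begin{theorem}\label{thm:large k}
For every sufficiently large $k$, we have $I_k(n)\geq \Omega_k\big(n^{3/2-\eps_k}\big)$, where $\eps_k=O\Big(\sqrt{\frac{\log\log k}{\log k}}\Big)$.
\end{theorem}

A small number of intersections is already enough to beat the Szemer\'edi--Trotter exponent.

\begin{theorem}\label{thm:nine}
We have $I_9(n)\geq \Omega(n^{1.337})$.
\end{theorem}

We do not determine the exponent of $I_k(n)$ for any fixed $k\geq 2$, and we obtain no improvement for $2\leq k\leq 8$. We also do not know whether the factor $m^{-\eps}$ in Theorem \ref{thm:main} can be removed for some fixed $t$.

\subsection{Lattice paths with few crossings}

A sequence of points $w_1,\dots,w_r\in\bR^d$ is \emph{$k$-crossing} if for every hyperplane $H$, the number of indices $j$ with $w_j\in H$ plus the number of indices $j$ for which $H$ strictly separates $w_j$ from $w_{j+1}$ is at most $k$. How long can such a sequence be in the grid $\{0,\dots,N\}^d$? Since the grid is covered by $N+1$ hyperplanes, the length is at most $k(N+1)$.

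The standard examples are the points of a convex curve, and these fall far short of this bound. Jarn\'ik \cite{Jarnik} proved that a strictly convex plane curve contains $O(N^{2/3})$ points of the grid, and the moment curve in $\bR^d$ contains only about $N^{1/d}$. Moreover, B\'ar\'any, Matou\v{s}ek and P\'or \cite{BMP} proved that a curve in $\bR^d$ meeting every hyperplane at most $d+1$ times is the union of boundedly many convex arcs. We show that for large $k$, the trivial bound is nearly correct.

\begin{theorem}\label{thm:lattice}
For every $d\geq 2$ and $\eps>0$ there exists $k$ such that, for all sufficiently large $N$, the grid $\{0,\dots,N\}^d$ contains a $k$-crossing sequence of at least $N^{1-\eps}$ distinct points.
\end{theorem}

Let us describe the construction. We write the index of a point in a large constant base $u$, with digits $x_1,\dots,x_L$, and take the point
\[\sum_{i=1}^L x_i(8u)^i\,(1,i,\dots,i^{d-1}).\]
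Thus the moment curve is evaluated at the position of a digit, which makes the coordinates larger only by a polylogarithmic factor. A linear function takes the value $\sum_i x_i(8u)^ip(i)$ at this point, where $p$ is a polynomial of degree less than $d$. Unless $i$ is close to a root of $p$, the $i$-th digit outweighs all the lower digits together. New crossings can therefore appear only at boundedly many scales, however large $L$ is.

To obtain incidences, we assign to each affine function $\varphi$ a curve through the points $(j,\varphi(w_j))$. For points on the moment curve, this is the grid construction of Elekes \cite{Elekes}. We then control the number of curves through $s$ points by random sampling, a standard step in incidence constructions, see for example Sheffer \cite{Sheffer}.

\medskip
\noindent
\textbf{Organization.} In Section \ref{sec:prelim}, we explain how to turn $k$-crossing sequences into curves. The lattice paths are constructed in Section \ref{sec:paths}, where we prove Theorem \ref{thm:lattice}. We prove Theorem \ref{thm:main} in Section \ref{sec:main}, and Theorems \ref{thm:large k} and \ref{thm:nine} in Section \ref{sec:k}.

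\section{Preliminaries on sequences and curves}\label{sec:prelim}

We write $[r]=\{1,\dots,r\}$. For a sequence of real numbers $g=(g_1,\dots,g_r)$, let
\[\crs(g)=|\{j\in[r]: g_j=0\}|+|\{j\in[r-1]: g_jg_{j+1}<0\}|.\]
So $w_1,\dots,w_r\in\bR^d$ is $k$-crossing exactly when $\crs(\varphi(w_1),\dots,\varphi(w_r))\leq k$ for every non-constant affine function $\varphi:\bR^d\to\bR$.

The number $\crs(g)$ depends only on the signs of the terms, and it is unchanged if a run of positive terms, or a run of negative terms, is replaced by a single term of that sign. Furthermore, inserting a term never decreases $\crs(g)$. Indeed, a term inserted between two terms of opposite signs is either zero, or has the opposite sign to one of them. In particular, every subsequence of a $k$-crossing sequence is $k$-crossing.

\begin{lemma}\label{lemma:drawing}
Let $r\geq 2$, and let $f^{(1)},\dots,f^{(n)}\in\bZ^r$. There are curves $\gamma_1,\dots,\gamma_n$, each the graph of a continuous piecewise quadratic function on $[1,r]$, with the following properties.
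\begin{enumerate}[label=(\roman*),nosep]
\item The curve $\gamma_i$ passes through $(j,f^{(i)}_j)$ for every $j\in[r]$.
\item For $i\neq i'$, the curves $\gamma_i$ and $\gamma_{i'}$ have exactly $\crs(f^{(i)}-f^{(i')})$ common points.
\item A point whose first coordinate is not an integer lies on at most two of the curves.
\end{enumerate}
\end{lemma}

\begin{proof}
Given distinct $\lambda_1,\dots,\lambda_n\in(0,1)$, let $\gamma_i$ be the graph of the function whose value at $j+z$ is
\[(1-z)f^{(i)}_j+zf^{(i)}_{j+1}+\lambda_iz(1-z)\qquad\text{for } j\in[r-1],\ z\in[0,1].\]
Then (i) holds. Let $g=f^{(i)}-f^{(i')}$ and $\mu=\lambda_i-\lambda_{i'}$, so that $0<|\mu|<1$. The common points of $\gamma_i$ and $\gamma_{i'}$ over the open interval $(j,j+1)$ correspond to the roots $z\in(0,1)$ of
\[(1-z)g_j+zg_{j+1}+\mu z(1-z).\]
If $g_jg_{j+1}<0$, this quadratic polynomial has exactly one such root. If $g_j=g_{j+1}=0$, it has none. In the remaining case $|(1-z)g_j+zg_{j+1}|\geq\min\{z,1-z\}>|\mu| z(1-z)$, so again there is no root. This proves (ii).

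Finally, we choose $\lambda_1,\dots,\lambda_n$ one by one. The curves drawn so far have finitely many intersection points, and the next curve passes through a given point with non-integer first coordinate for at most one value of its parameter. Avoiding finitely many values at each step, we ensure (iii).
\end{proof}

All our configurations are subfamilies of the one in the next lemma.

\begin{lemma}\label{lemma:grid}
Let $w_1,\dots,w_r\in\{0,\dots,W\}^d$ be a $k$-crossing sequence with $r\geq 2$, and let $M,Q$ be positive integers with $dQW\leq M$. Then there is a $k$-intersecting family $\cC_0$ of $MQ^d$ curves, each containing $r$ points of the grid $\cP_0=[r]\times[2M]$, such that every point outside $\cP_0$ lies on at most two of the curves.

Moreover, if $2\leq s\leq d+1$ and any $s$ of the points $w_1,\dots,w_r$ are affinely independent, then any $s$ points of $\cP_0$ lie on at most $Q^{d-s+1}$ curves of $\cC_0$.
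\end{lemma}

\begin{proof}
For each pair $(a,y)\in[M]\times[Q]^d$, consider the sequence $(a+\langle y,w_j\rangle)_{j\in[r]}$, whose terms lie in $[2M]$. Let $\cC_0$ be the family obtained from these sequences by Lemma \ref{lemma:drawing}. The difference of two of the sequences is $(\varphi(w_j))_{j\in[r]}$, where the affine function $\varphi$ is either non-constant or a nonzero constant. Hence $\cC_0$ is $k$-intersecting. Every point of a curve with integer first coordinate belongs to $\cP_0$, so points outside $\cP_0$ lie on at most two curves.

Now suppose that a curve contains the distinct points $(j_1,z_1),\dots,(j_s,z_s)\in\cP_0$. Then $j_1,\dots,j_s$ are distinct, and the corresponding pair $(a,y)$ satisfies
\[\langle y,w_{j_\ell}-w_{j_1}\rangle=z_\ell-z_1\qquad\text{for }\ell=2,\dots,s.\]
These $s-1$ equations are linearly independent, so their solutions are determined by some $d-s+1$ of the coordinates of $y$. This leaves at most $Q^{d-s+1}$ choices for $y$, and $y$ determines $a$.
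\end{proof}

\section{Lattice paths with few crossings}\label{sec:paths}

\subsection{Sums over digits}\label{subsec:digits}

Let $u\geq 2$ and $L\geq 1$ be integers. We order the strings $x=(x_1,\dots,x_L)\in\{0,\dots,u-1\}^L$ by the value of $\sum_i x_iu^{i-1}$, so $x_L$ is the most significant digit. In this subsection, we bound $\crs(g)$ for sequences of the form
\begin{equation}\label{eq:g}
g(x)=\sum_{i=1}^Lc_ix_i+h(x),
\end{equation}
where $c_1,\dots,c_L\in\bR$ and all values of $h$ lie in an interval of length $E$. We refer to the indices $i\in[L]$ as \emph{levels}. The level $i$ is \emph{dominant} if
\[|c_i|>(u-1)\sum_{\ell<i}|c_\ell|+E,\]
and in this case its \emph{sign} is the sign of $c_i$.

For $0\leq i\leq L$, an \emph{$i$-block} is a segment of the sequence $g$ obtained by fixing $x_{i+1},\dots,x_L$. Thus, the $0$-blocks are the single terms, every $i$-block with $i\geq 1$ is a concatenation of $u$ consecutive $(i-1)$-blocks, and the only $L$-block is $g$.

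If we estimated $\crs$ block by block, the steps joining consecutive blocks would cost two crossings at every level. We avoid this loss by including these steps in the count from the start. For $\tau\in\{-1,1\}$, let
\[N_i^\tau=\max\{\crs(-\tau,A,\tau): A\text{ is an $i$-block}\},\]
where $(-\tau,A,\tau)$ is the sequence $A$ with the term $-\tau$ added at the beginning and the term $\tau$ added at the end. Note that $N_0^\tau=1$, that $N_i^\tau\geq 1$ for all $i$, and that $\crs(g)\leq N_L^\tau$.

\begin{lemma}\label{lemma:rules}
Let $\tau\in\{-1,1\}$.
\begin{enumerate}[label=(\roman*),nosep]
\item For every $0\leq i\leq L$, we have $N_i^{-\tau}\leq N_i^\tau+2$.
\item For every level $i$, we have $N_i^\tau+1\leq u(N_{i-1}^\tau+1)$.
\item If the level $i$ is dominant with sign $\tau$, then $N_i^\tau\leq N_{i-1}^\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ be an $i$-block. Part (i) follows from $\crs(\tau,A,-\tau)\leq\crs(A)+2\leq\crs(-\tau,A,\tau)+2$.

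For the other two parts, write $A=(A_1,\dots,A_u)$, where the $A_j$ are $(i-1)$-blocks. Inserting the terms $\tau,-\tau$ between any two consecutive blocks gives
\[\crs(-\tau,A,\tau)\leq\sum_{j=1}^u\crs(-\tau,A_j,\tau)+u-1\leq uN_{i-1}^\tau+u-1,\]
which proves (ii).

In (iii), we may assume by symmetry that $\tau=1$. By dominance, every term of $A_j$ is smaller than every term of $A_{j+1}$. Hence, there is an index $j$ such that all terms before $A_j$ are negative and all terms after $A_j$ are positive: take the first block with a nonnegative term, or the last block if there is none. Then $\crs(-1,A,1)=\crs(-1,A_j,1)\leq N_{i-1}^{1}$.
\end{proof}

\begin{lemma}\label{lemma:digits}
Suppose that at most $b$ levels are not dominant, and that the signs of the dominant levels, listed in order, change at most $\sigma$ times. Then $\crs(g)<2(\sigma+1)u^b$.
\end{lemma}

\begin{proof}
For $0\leq i\leq L$, let $\tau_i$ be the sign of the last dominant level in $[i]$. If $[i]$ contains no dominant level, let $\tau_i$ be the sign of the first dominant level in $[L]$, or $1$ if there is none. Consider the numbers $N_i^{\tau_i}+1$, the first of which is equal to $2$. By Lemma \ref{lemma:rules}, this number is multiplied by at most $u$ at a level which is not dominant, it increases by at most $2$ at a dominant level with $\tau_i\neq\tau_{i-1}$, and it does not increase at any other level. Therefore, $N_L^{\tau_L}+1\leq(2+2\sigma)u^b$.
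\end{proof}

\subsection{The construction}

We need to know that a polynomial varies slowly around all but a few integers. The next lemma is a crude form of the classical estimates for the logarithmic derivative of a polynomial.

\begin{lemma}\label{lemma:polynomial}
Let $p$ be a nonzero polynomial of degree less than $d$. For all but at most $4d(2+\ln 2d)$ integers $i$, we have $p(i)\neq 0$ and
\begin{equation}\label{eq:slow}
|p(z)|\leq e^{|z-i|}|p(i)|\qquad\text{for every }z\in\mathbb{C}.
\end{equation}
\end{lemma}

\begin{proof}
Below, $\xi$ runs over the complex roots of $p$, counted with multiplicity. Call an integer $i$ \emph{good} if it is not a root and $\sum_\xi 1/|i-\xi|\leq 1$. For a good $i$,
\[\frac{|p(z)|}{|p(i)|}\leq\prod_\xi\Big(1+\frac{|z-i|}{|i-\xi|}\Big)\leq e^{|z-i|}.\]

To count the remaining integers, let each root $\xi$ give weight $1/\max\{1,|i-\xi|\}$ to every integer $i$ with $|i-\xi|\leq 2d$. The roots at distance more than $2d$ from $i$ contribute less than $1/2$ to $\sum_\xi 1/|i-\xi|$. Hence, an integer which is not good receives weight more than $1/2$. On the other hand, the total weight given by one root is at most $2\big(1+\sum_{j=1}^{2d}1/j\big)\leq 2(2+\ln 2d)$. As there are fewer than $d$ roots, the lemma follows.
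\end{proof}

We now construct the lattice paths. For the proof of Theorem \ref{thm:main}, it is important that the bound on the number of crossings survives when each point is moved within a unit cube.

\begin{proposition}\label{prop:path}
Let $d\geq 2$ and $0<\delta\leq 1$, and set
\[u=\max\{2d,\lceil 16^{1/\delta}\rceil\}\qquad\text{and}\qquad K(d,\delta)=2d\,u^{\lfloor 4d(2+\ln 2d)\rfloor}.\]
For every $r\geq 2$ there are distinct points $v_1,\dots,v_r\in\{0,\dots,W\}^d$, where $W=O_{d,\delta}(r^{1+\delta})$, such that every sequence $w_1,\dots,w_r$ with $w_j\in v_j+[0,1]^d$ is $K(d,\delta)$-crossing.
\end{proposition}

\begin{proof}
It suffices to consider $r=u^L$, since otherwise we can round $r$ up to a power of $u$ and pass to a subsequence. Let $B=8u$. We index the points by the strings $x\in\{0,\dots,u-1\}^L$, ordered as before, and define
\[v(x)=\sum_{i=1}^Lx_iB^i\,(1,i,\dots,i^{d-1}).\]
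The first coordinates of these points are distinct. All coordinates are nonnegative integers of size at most
\[uL^dB^L=O_{d,\delta}(16^Lu^L)=O_{d,\delta}(r^{1+\delta}),\]
where we used that $16\leq u^\delta$.

Let $w(x)\in v(x)+[0,1]^d$, and let $\varphi(w)=a+\langle y,w\rangle$, where $y=(y_0,\dots,y_{d-1})\neq 0$. Put $p(z)=\sum_jy_jz^j$. Then the sequence $g(x)=\varphi(w(x))$ has the form (\ref{eq:g}) with
\[c_i=B^ip(i),\qquad h(x)=a+\langle y,w(x)-v(x)\rangle,\qquad E=\sum_j|y_j|.\]

We claim that every level $i$ which satisfies the conclusion of Lemma \ref{lemma:polynomial} is dominant. Indeed, $c_i\neq 0$, and (\ref{eq:slow}) gives $|c_\ell|\leq (e/B)^{i-\ell}|c_i|$ for $\ell<i$. Therefore,
\[(u-1)\sum_{\ell<i}|c_\ell|\leq\frac{(u-1)e}{8u-e}|c_i|<\frac12|c_i|.\]
Furthermore, Cauchy's estimate and (\ref{eq:slow}) give $|y_j|\leq\max_{|z|=1}|p(z)|\leq e^{i+1}|p(i)|$ for every $j$. As $i\geq 1$ and $u\geq 2d$, we get
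\[E\leq de\Big(\frac eB\Big)^i|c_i|\leq\frac{de^2}{8u}|c_i|<\frac12|c_i|.\]
This proves the claim, so at most $4d(2+\ln 2d)$ levels are not dominant. The sign of a dominant level $i$ is the sign of $p(i)$, so these signs change at most $d-1$ times. Lemma \ref{lemma:digits} now shows that $\crs(g)\leq K(d,\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
We may assume that $\eps<1$. Apply Proposition \ref{prop:path} with $\delta=\eps$ and $r=\lceil N^{1-\eps}\rceil$. The sequence $v_1,\dots,v_r$ is $K(d,\eps)$-crossing, and $W=O_{d,\eps}(N^{1-\eps^2})$ is at most $N$ when $N$ is large.
\end{proof}

\section{Curves with $s$ degrees of freedom}\label{sec:main}

In this section, we prove Theorem \ref{thm:main}. The points $v(x)$ satisfy many short affine relations, so the second part of Lemma \ref{lemma:grid} does not apply to them. When the dimension is large, a small perturbation destroys all these relations.

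\begin{lemma}\label{lemma:independent}
Let $s\geq 2$, $0<\eps\leq 1$ and $d=s+\lceil s/\eps\rceil$. For every $r\geq s$ there is a $K(d,\eps)$-crossing sequence $w_1,\dots,w_r\in\{0,\dots,W\}^d$ with $W=O_{s,\eps}(r^{1+2\eps})$, in which any $s$ points are affinely independent.
\end{lemma}

\begin{proof}
Let $v_1,\dots,v_r$ be given by Proposition \ref{prop:path} with $\delta=\eps$, and let $q=\lceil r^\eps\rceil$. We choose the points
\[w_j\in qv_j+\{0,\dots,q-1\}^d\]
one by one, so that $w_j$ does not lie in the affine span of any set of at most $s-1$ earlier points. There are at most $r^{s-1}$ such spans. Each has dimension at most $s-2$, and so contains at most $q^{s-2}$ of the $q^d$ candidates for $w_j$. Since $q^{d-s}\geq r^s$, a suitable candidate exists.

Any $s$ of the resulting points are affinely independent, and their coordinates are $O_{s,\eps}(qr^{1+\eps})$. As $w_j/q\in v_j+[0,1]^d$, the sequence $(w_j/q)_{j\in[r]}$ is $K(d,\eps)$-crossing, and hence so is $(w_j)_{j\in[r]}$.
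\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\eps<1/2$. In this proof, the implied constants depend only on $s$ and $\eps$. Let
\[\rho=m^{-\eps}\Big(\frac{m^s}{n}\Big)^{\frac1{2s-1}},\]
so that our goal is to find a configuration with $\Omega(n\rho+m+n)$ incidences.

Taking $n$ segments with distinct slopes through a common point, and placing $m-1$ further points on one of them, we get $m+n-1$ incidences. This is enough if $n\leq m^{1/2}$, since then $n\rho\leq m$. It is also enough if $\rho$ is bounded. So we may assume that $n\geq m^{1/2}$ and that $\rho$ is sufficiently large. The first assumption gives $\rho\leq m^{1/2-\eps}$, so $m$ is large as well.

Let $r=\lfloor\rho\rfloor$, and take $d$, $W$ and $w_1,\dots,w_r$ from Lemma \ref{lemma:independent}. Set
\[M=\Big\lfloor\frac m{2r}\Big\rfloor\qquad\text{and}\qquad Q=\Big\lfloor\frac M{dW}\Big\rfloor.\]
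Since $r^{2\eps}\leq m^\eps$, we have $M/(dW)=\Omega(m^{1-\eps}/r^2)$, and $m^{1-\eps}/r^2\geq m^\eps$. Hence, $Q$ is a positive integer with $Q=\Omega(m^{1-\eps}/r^2)$. By the definition of $\rho$,
\[MQ^{s-1}=\Omega\Big(\frac{m^{s-\eps(s-1)}}{r^{2s-1}}\Big)=\Omega(nm^{\eps s}).\]
As $s\geq 2$ and $m$ is large, we conclude that
\begin{equation}\label{eq:room}
MQ^{s-1}\geq nm^\eps.
\end{equation}

Let $\cP_0$ and $\cC_0$ be given by Lemma \ref{lemma:grid}. Then $|\cP_0|\leq m$ and $|\cC_0|=MQ^d\geq n$. Let $\cC$ be a uniformly random $n$-element subfamily of $\cC_0$, and let $t=\max\{K(d,\eps),\lceil s/\eps\rceil+1\}$. Any $s$ points of $\cP_0$ lie on at most $Q^{d-s+1}$ curves of $\cC_0$, so by (\ref{eq:room}), the probability that they lie on at least $t$ curves of $\cC$ is at most
\[\Big(Q^{d-s+1}\cdot\frac n{MQ^d}\Big)^t\leq m^{-\eps t}<m^{-s}.\]
By the union bound, we can fix $\cC$ such that any $s$ points of $\cP_0$ lie on fewer than $t$ of its curves. A point outside $\cP_0$ lies on at most two curves, and any two curves meet at most $K(d,\eps)\leq t$ times. Thus, $\cC$ has $s$ degrees of freedom and multiplicity $t$.

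Finally, let $\cP$ be any set of $m$ points containing $\cP_0$. Every curve of $\cC$ contains $r$ points of $\cP_0$, so $I(\cP,\cC)\geq nr\geq n\rho/2$. The better of this configuration and the configuration of segments has $\Omega(n\rho+m+n)$ incidences, as required.
\end{proof}

\section{Curves with at most $k$ pairwise intersections}\label{sec:k}

\subsection{Large $k$}

Here, neither the perturbation nor the random sampling is needed.

\begin{lemma}\label{lemma:balanced}
Fix $d,k$ and $\beta\geq 1$. Suppose that for every $r\geq 2$ there is a $k$-crossing sequence of length $r$ in $\{0,\dots,W\}^d$ with $W=O(r^\beta)$. Then
\[I_k(n)\geq\Omega\Big(n^{1+\frac1{1+\beta+1/d}}\Big).\]
\end{lemma}

\begin{proof}
Let $c>0$ be a small constant, let $n$ be large, and take a sequence of length $r=\lfloor cn^{1/(1+\beta+1/d)}\rfloor$. Set $M=\lfloor n/(2r)\rfloor\geq n/(4r)$ and $Q=\lfloor M/(dW)\rfloor$. Since $M/(dW)=\Omega(n/r^{1+\beta})$ and $n/r^{1+\beta}\geq r^{1/d}/c$, we have $Q^d\geq 4r$ if $c$ is small enough. Hence, Lemma \ref{lemma:grid} provides $MQ^d\geq n$ curves which form a $k$-intersecting family, and a set of at most $n$ points of which each curve contains $r$. Any $n$ of these curves give $nr$ incidences.
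\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large k}]
We apply Proposition \ref{prop:path} with $\delta=1/d$. Then $u=16^d$ and $K(d,1/d)=\exp(O(d^2\log d))$, so we can choose $d=\Omega(\sqrt{\log k/\log\log k})$ with $K(d,1/d)\leq k$. Lemma \ref{lemma:balanced} with $\beta=1+1/d$ gives the exponent
\[1+\frac1{2+2/d}=\frac32-\frac1{2d+2}.\qedhere\]
\end{proof}

\subsection{Nine intersections}

For $d=2$, the exponent in Lemma \ref{lemma:balanced} exceeds $4/3$ exactly when $\beta<3/2$, that is, when the path beats Jarn\'ik's bound for convex curves. We achieve this with binary digits and a more careful count.

\begin{proposition}\label{prop:nine}
For every $r\geq 2$ there is a $9$-crossing sequence of length $r$ in $\{0,\dots,W\}^2$ with $W=O(r^{1.46})$.
\end{proposition}

\begin{proof}
We may assume that $r=2^L$. Let $B=11/4$, and define $b_1=1$ and $b_i=\lceil Bb_{i-1}\rceil$ for $i\geq 2$. Then $b_i=O(B^i)$, and $b_{i-j}\leq B^{-j}b_i$ for $0\leq j<i$. For $x\in\{0,1\}^L$, let
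\[v(x)=\sum_{i=1}^Lx_ib_i\,(1,i).\]
The coordinates of these points are $O(LB^L)=O(r^{1.46})$, since $B<2^{1.46}$.

Let $\varphi$ be a non-constant affine function, and let $g(x)=\varphi(v(x))$. Then $g$ has the form (\ref{eq:g}) with $u=2$, $E=0$ and $c_i=b_ip(i)$, where $p$ is a nonzero polynomial of degree at most $1$. We use the notation of Section \ref{subsec:digits}, and write $R_i=\sum_{\ell<i}|c_\ell|$. Note that $\sum_{j\geq1}B^{-j}=4/7$ and $\sum_{j\geq 1}jB^{-j}=44/49$.

If $p$ is constant, all levels are dominant with the same sign, so $\crs(g)\leq 1$. Otherwise, after multiplying $\varphi$ by a nonzero number, we may assume that $p(i)=\xi-i$ for some $\xi\in\bR$. If $p(i)\geq-1$, then
\begin{equation}\label{eq:R}
R_i\leq b_i\sum_{j\geq1}(p(i)+j)B^{-j}=b_i\Big(\frac47p(i)+\frac{44}{49}\Big),
\end{equation}
so the level $i$ is dominant unless $-4/7\leq p(i)\leq 44/21$. If $p(i)<-1$, then $|p(i)+j|\leq(|p(i)|-1)+(j-1)$ for $j\geq 1$, so
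\[R_i\leq b_i\Big(\frac47(|p(i)|-1)+\frac{16}{49}\Big)<|c_i|,\]
and the level $i$ is dominant. The interval $[-4/7,44/21]$ has length $8/3$, so at most three levels are not dominant. Moreover, every level after a dominant level of sign $-1$ is again dominant with sign $-1$. Let $i_0$ be the last level which is not of this kind, or $i_0=0$ if there is none. By Lemma \ref{lemma:rules}(iii), it suffices to prove that $N_{i_0}^{-1}\leq 9$.

If at most two levels are not dominant, parts (ii) and (iii) of Lemma \ref{lemma:rules} give $N_{i_0}^{1}+1\leq 2\cdot 2^2$, and part (i) gives $N_{i_0}^{-1}\leq 9$.

Suppose now that three levels are not dominant. Then they are consecutive, say $i,i+1,i+2$, the number $\theta=p(i)$ satisfies $10/7\leq\theta\leq 44/21$, and $i_0=i+2$. Let $A$ be an $i_0$-block, and write $A=(A_1,\dots,A_8)$, where the $A_j$ are $(i-1)$-blocks. The levels below $i$ are dominant with sign $1$, so $\crs(-1,A_j,1)=1$, and the largest and smallest terms of $A_j$ differ by $R_i$. Call $A_j$ \emph{active} if $\min A_j\leq 0\leq\max A_j$. We make two observations.

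First, at most four of the blocks are active. Indeed, by (\ref{eq:R}), if $\theta\geq 1.7$, then
\[|c_{i+1}|\geq\frac{11}4(\theta-1)b_i>\Big(\frac47\theta+\frac{44}{49}\Big)b_i\geq R_i,\]
and if $\theta\leq 1.7$, then $|c_{i+2}|\geq 0.3B^2b_i>2b_i>R_i$. Choose $\ell\in\{i+1,i+2\}$ with $|c_\ell|>R_i$, and pair up the blocks which differ only in the digit $x_\ell$. The two blocks of a pair are translates of each other by $c_\ell$, so they cannot both be active.

Second, the first term of $A_{j+1}$ is at most the last term of $A_j$. To see this, note that in passing from one to the other, some digit $x_\ell$ with $i\leq\ell\leq i+2$ changes from $0$ to $1$, and all the lower digits change from $1$ to $0$. As $c_1,\dots,c_{i+1}$ are positive, $g$ changes by $c_\ell-R_\ell$, which is at most $0$ because the level $\ell$ is not dominant.

Now consider the sequence $(1,A,-1)$, and replace every active block $A_j$ by $(-1,A_j,1)$. This does not decrease $\crs$, and each of these at most four segments contributes $1$. What remains are at most five stretches, each consisting of a term $1$, some consecutive inactive blocks (possibly none), and a term $-1$. An inactive block is entirely positive or entirely negative, and by the second observation, a negative block is never directly followed by a positive one. So each stretch contributes exactly $1$. Altogether, $\crs(1,A,-1)\leq 4+5=9$.
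\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nine}]
By Proposition \ref{prop:nine}, we can apply Lemma \ref{lemma:balanced} with $d=2$, $k=9$ and $\beta=1.46$. The resulting exponent is $1+1/2.96>1.337$.
\end{proof}

\end{document}
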